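# Every Pure Differentially Private Mechanism from One Anonymous Shuffle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $\varepsilon$-differentially private mechanism with finite domain and range can be run without a curator, by a one-round protocol in the shuffle model that is again $\varepsilon$-differentially private, with the same $\varepsilon$ and with $\delta=0$. The output is within any prescribed total variation distance of the mechanism's output. The protocol uses no cryptographic assumption and no shared randomness. It runs in deterministic polynomial time when the mechanism has polynomial-size branching programs. Such a general simulation was previously known only under approximate or computational privacy. We also give a secure summation protocol with logarithmically many messages whose security holds for every individual view. It yields pure private summation with optimal error and $O(\log n)$ messages per participant in the worst case, answering a question of Ghazi, Kumar and Manurangsi (2023).

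## 1 Introduction

Differential privacy (DP) [DMNS06] limits what an observation can reveal about one person's data. Pure DP imposes this limit on every possible observation, however unlikely. Approximate DP allows it to fail with a small probability $\delta$.

We study whether pure DP needs a trusted curator. In the *shuffle model* [Bit17, CSUZZ19, EFMRTT19], each of $n$ participants sends messages through an anonymous channel. An untrusted analyzer receives them in random order, and this entire view must be private.

**The Gap for Pure Privacy.** Kerschbaum, Lee and Wu [KLW25] gave a pure DP sparse histogram algorithm with optimal error and deterministic linear running time. One motivation was that distributed protocols had matched central accuracy for this task only under approximate DP. They obtain a pure counterpart by evaluating their algorithm with general multiparty computation. The same issue arises for every other task, and one would like to settle it with anonymity alone.

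**Rare Views.** Shuffling computes sums with statistical security [IKOS06]. Bitansky, Erabelli, Garg and Ishai [BEGI25] recently showed that it computes every function with statistical security. This yields only approximate DP, because an unlikely view may expose an input completely. Perfect security would suffice, but it is impossible already for modular sums [CY21].

**The Purification Barrier.** A curator can remove a small $\delta$ by occasionally releasing a uniform output [BV19]. This requires $\delta$ to be smaller than the reciprocal of the number of outputs. In a distributed protocol the outputs are whole views, and reducing $\delta$ lengthens the messages, which creates more views. To our knowledge, the pure shuffle protocols that improve on local privacy are all built from noisy sums [GGKMPV20, CY21, GKM23].

> *Research Question: Can every pure DP mechanism be implemented in the shuffle model with the same privacy and accuracy?*

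### 1.1 Our Contributions

We answer this question positively. Along the way we obtain a summation protocol of independent interest.

**General Mechanisms.**

**Theorem 1.1** (Informal version of Theorem 4.1). *For every $\varepsilon$-DP mechanism $\mathcal M$ with finite domain and range, and every $\beta>0$, there is a one-round $\varepsilon$-DP shuffle protocol whose output is within total variation distance $\beta$ of that of $\mathcal M$. If $\mathcal M$ ignores the order of its inputs, all participants run the same randomizer. The running time is deterministic and polynomial in the branching program size of $\mathcal M$, in $\log(1/\beta)$ and in $\log(2+1/\varepsilon)$.*

| Result | Mechanisms | Privacy of the view |
|---|---|---|
| [IKOS06, BBGN20] | noisy sums | approximate |
| [GGKMPV20, CY21, GKM23] | noisy sums | pure |
| [HIKR23] | all | computational |
| [BEGI25] | all | approximate |
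| **Theorem 1.1** | **all** | **pure, same $\varepsilon$** |

*Table 1: Central mechanisms that can be run with one shuffle.*

Thus every accuracy bound for a finite task under central pure DP also holds in the shuffle model, up to the arbitrarily small loss $\beta$. In contrast, pure protocols with a single message per participant are no stronger than local ones [BC20].

**Summation.** Call a protocol *pointwise $\eta$-secure* if any two inputs with the same function value give every view the same probability, up to a factor $e^{\eta}$.

**Theorem 1.2** (Informal version of Theorem 4.2). *Sums in any finite Abelian group of order $q$ can be computed in the shuffle model with pointwise $\eta$-security and failure probability $\beta$, using $O(\log\frac{qn}{\eta\beta})$ messages per participant. Security holds for every subset of the participants.*

The previous protocol with this guarantee uses $\tilde O(qn/\eta)$ messages [CY21]. Our communication is optimal for $q=2$ and constant $\beta$ (Proposition A.3).

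Theorem 1.2 turns any pure DP protocol based on secure aggregation into a pure shuffle protocol, and preserves its resistance to collusion. Table 2 shows the result for summation. Ghazi, Kumar and Manurangsi [GKM23] asked whether $O(\log n/\varepsilon)$ messages suffice in the worst case for binary inputs. We use $O(\log n)$ messages, even for real inputs.

| Protocol | Error | Messages per participant |
|---|---|---|
| [GGKMPV20] | $\tilde O(\varepsilon^{-3/2})$ | $O_\varepsilon(\log^3 n)$, always |
| [CY21] | $O(1/\varepsilon)$ | $\mathrm{poly}(n)$, always |
| [GKM23] | $O(1/\varepsilon)$ | $O(\log^3 n/\varepsilon)$, in expectation |
| **Corollary A.2** | $(\sqrt2+O(1/n))/\varepsilon$ | $O(\log n)$, always |

*Table 2: Pure DP summation of numbers in $[0,1]$. Our messages have $O(\log n)$ bits. The earlier ones are shorter.*

**Scope.** Theorem 1.1 uses the standard definition of the shuffle model, in which all participants follow the protocol and the analyzer is the adversary. It gives no guarantee if participants drop out or collude with the analyzer. Some such restriction is necessary. Selection among $k$ candidates needs $O(\log k)$ participants centrally, but $\Omega(\sqrt k)$ if privacy must survive the loss of two thirds of them [CU21]. The overhead in Theorem 1.1 is a large polynomial.

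**Technical Overview.**

*Summation.* Participants split their inputs into random shares, as in [IKOS06]. We show that the shuffled shares leak noticeably only when nearly all of them lie in one of a small family of sets defined by characters. With small probability, a participant ignores its input and sends messages biased toward a random such set. Two participants doing this explain the dangerous views far better than any honest execution does.

*Purification.* We split each encoding into a long part that is independent of the input and a short part that carries the input. Erasing the short part erases all information about the inputs. A participant who erases it can therefore safely imitate the rare failures of the long part. As a result, $\delta$ only has to be small relative to the number of values of the short part.

*General Functions.* We build oblivious transfer in this split form, with a six-bit short part, and purify it. Perfect garbling then gives every function. A last transformation, which uses purification again, removes participant identities.

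**Organization.** Section 2 defines the problem. Section 3 gives our tools, including distributed purification. Section 4 proves Theorem 1.1 from two building blocks, which are constructed in Appendices A–C. Appendix D discusses related work.

## 2 Problem Description

**Notation.** Write $[n]=\{1,\dots,n\}$. Inequalities between functions on a finite set hold at every point. For distributions, or random variables with those distributions, $P\approx_\eta Q$ means $e^{-\eta}Q\le P\le e^\eta Q$. Throughout, $n\ge2$ and $\eta,\beta\in(0,1/2]$.

**Computational Model.** Algorithms use fair coins. As in [KLW25], *deterministic time* $T$ means at most $T$ steps for every input and every outcome of the coins. A function has *branching programs of size $S$* if each output bit has a deterministic branching program of that size. Polynomial-size formulas have polynomial-size branching programs, as do logarithmic-space computations with polynomial-size lookup tables.

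### 2.1 Differentially Private Protocols

A protocol consists of randomizers $R_1,\dots,R_n$ and an analyzer. Participant $i$ applies $R_i$ to its input $x_i$ using private coins.

- In a *shuffle protocol*, each randomizer outputs a fixed number $m$ of messages. The *view* consists of all $nm$ messages in uniformly random order.
- In an *aggregation protocol* over a finite Abelian group, each randomizer outputs one group element. The *view* is their sum.

The analyzer computes the output from the view. A protocol is *symmetric* if $R_1=\dots=R_n$. A function or mechanism is *order-invariant* if permuting the participants does not change its output distribution.

**Privacy Guarantee.** Two datasets are neighbors if they differ in one participant's input. A mechanism $\mathcal M$ is $\varepsilon$-DP if $\mathcal M(x)\approx_\varepsilon\mathcal M(x')$ for all neighbors. A protocol is $\varepsilon$-DP if the map from datasets to views is.

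**Definition 2.1.** A protocol *$(\eta,\beta)$-computes* $f$ if it outputs $f(x)$ with probability at least $1-\beta$ on every $x$, and $\mathrm{View}(x)\approx_\eta\mathrm{View}(x')$ whenever $f(x)=f(x')$.

Up to a factor of two in $\eta$, this is the likelihood-ratio security of Cheu and Yan [CY21].

**Utility Guarantee.** We bound the total variation distance $\mathrm{TV}$ between the outputs of the protocol and of the mechanism, on every dataset.

## 3 Preliminaries

### 3.1 Composition and Garbling

The relation $\approx_\eta$ is preserved by randomized post-processing, and its parameters add over independent copies. We need one more rule.

**Lemma 3.1.** *Let $\mathcal K$ be a randomized map between finite sets such that $\mathcal K(v)\approx_\eta\mathcal K(v')$ whenever $f(v)=f(v')$. If random variables $V,V'$ satisfy $f(V)\approx_\varepsilon f(V')$, then $\mathcal K(V)\approx_{\varepsilon+\eta}\mathcal K(V')$.*

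*Proof.* Fix an output $o$, and let $s_z=\min_{v:f(v)=z}\Pr[\mathcal K(v)=o]$. Then
$$\Pr[\mathcal K(V)=o]\le e^\eta\sum_z\Pr[f(V)=z]s_z\le e^{\eta+\varepsilon}\sum_z\Pr[f(V')=z]s_z\le e^{\eta+\varepsilon}\Pr[\mathcal K(V')=o].$$
The other direction is symmetric. ∎

**Fact 3.2** (Perfect decomposable encodings [IK02]; see also [FKN94]). *Let $f:\{0,1\}^a\to\{0,1\}^t$ have branching programs of size $S$. In deterministic time $\mathrm{poly}(a,t,S)$ one can sample equal-length strings $(L_{j,0},L_{j,1})_{j\in[a]}$ with the following property. For every $w$, the tuple $L_w=(L_{j,w_j})_{j\in[a]}$ can be decoded to $f(w)$ in polynomial time, and its distribution depends only on $f(w)$.*

### 3.2 Distributed Purification

Consider an aggregation protocol over $A\times H$. Call it *split* if the $A$-component of each $R_i(x_i)$ has a distribution that does not depend on $x_i$. The following is a distributed counterpart of the purification of Balcer and Vadhan [BV19].

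**Algorithm 1: Purified randomizer.** The parameters are $\gamma\in(0,1)$ and a distribution $\nu$ on $A$. Let $U$ be uniform on $H$, and let $Z\sim\nu$ be independent of $U$.

1. With probability $1-\gamma$, output $R_i(x_i)$.
2. With probability $\gamma/2$, output $(0,U)$.
3. With probability $\gamma/2$, output $(Z,U)$.

**Proposition 3.3.** *Let $P_x$ be the distribution of the view of a split protocol. Suppose that whenever $f(x)=f(x')$,*
$$P_x(a,h)\le e^\eta P_{x'}(a,h)+\delta\,\nu(a)\quad\text{for all }(a,h),\qquad\text{where }\ \delta\le\frac{\eta(\gamma/2)^n}{|H|}.$$
*Then the purified views satisfy $\tilde P_x\approx_\eta\tilde P_{x'}$ whenever $f(x)=f(x')$. Purification preserves symmetry and adds at most $n\gamma$ to the failure probability.*

*Proof.* Write $\tilde P_x=(1-\gamma)^nP_x+T$, where $T$ collects the executions in which someone uses line 2 or 3. In these executions the $H$-component is uniform and independent of the $A$-component. Since the protocol is split, $T$ does not depend on $x$.

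Consider the executions in which participant 1 uses line 3 and everyone else uses line 2. They give $T(a,h)\ge(\gamma/2)^n\nu(a)/|H|$, so $\delta\nu(a)\le\eta T(a,h)$. Hence
$$\tilde P_x\le e^\eta(1-\gamma)^nP_{x'}+(1+\eta)T\le e^\eta\tilde P_{x'}.$$
The remaining claims are immediate. ∎

The condition on $\delta$ does not involve $|A|$. We can therefore enlarge $A$ to reduce $\delta$, provided that $H$ stays fixed.

## 4 Pure Differentially Private Mechanisms in the Shuffle Model

**Theorem 4.1.** *Let $\varepsilon>0$, and let $\mathcal M:(\{0,1\}^b)^n\to\{0,1\}^t$ be $\varepsilon$-DP. There is a shuffle protocol, symmetric if $\mathcal M$ is order-invariant, with the following properties.*

- ***Privacy Guarantee:** The protocol is $\varepsilon$-DP.*
- ***Utility Guarantee:** On every $x$, its output is within total variation distance $\beta$ of $\mathcal M(x)$.*
- ***Running Time:** Suppose that $F(x,r)$ has branching programs of size $S$, and that for uniform $r\in\{0,1\}^\ell$ and every $x$,*
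$$\mathrm{TV}(F(x,r),\mathcal M(x))\le\delta_0:=2^{-t-4}\beta(1-e^{-\varepsilon}).$$
*Given these programs, the randomizers and the analyzer run in deterministic time $\mathrm{poly}(n,b,t,\ell,S,\log\frac1\beta,\log(2+\frac1\varepsilon))$.*

**Remark.** Such an $F$ always exists, by rounding the output probabilities of $\mathcal M$ to multiples of $2^{-\ell}$. Any finite input domain can be encoded by bit strings, with unused strings representing a fixed element.

**Roadmap.** Section 4.1 states the building blocks and the protocol. Section 4.2 proves the theorem, and Section 4.3 gives two applications.

### 4.1 Overview of the Protocol

**Theorem 4.2** (Summation; Appendix A). *Let $G$ be a finite Abelian group of order $q\ge2$. There is a symmetric shuffle protocol that $(\eta,\beta)$-computes $x_1+\dots+x_n$, in which each participant sends $m=O(\log\frac{qn}{\eta\beta})$ elements of $G$. Its security also holds when only a subset of the participants sends messages. For $G=\mathbb F_2^s$ and $G=\mathbb Z_{2^s}$, the randomizer runs in deterministic time $\mathrm{poly}(s,m)$.*

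**Theorem 4.3** (General functions; Appendices B and C). *Let $f:(\{0,1\}^b)^n\to\{0,1\}^t$ have branching programs of size $S$. There is an aggregation protocol over some $\mathbb F_2^s$ that $(\eta,\beta)$-computes $f$. Both $s$ and its deterministic running time are $\mathrm{poly}(n,b,t,S,\log\frac1{\eta\beta})$. If $f$ is order-invariant, the protocol can be made symmetric.*

Each block costs a little privacy. We pay for this in advance by mixing the mechanism with the uniform distribution.

If $\mathcal M$ is order-invariant, first replace $F(x,r)$ by $F(\mathrm{sort}(x),r)$. This preserves the approximation. It also keeps the branching programs polynomial, since sorting takes logarithmic space.

Let $\gamma\in(\beta/4,\beta/2]$ be a power of two. Using extra random bits, let $F'$ output a uniform string with probability $\gamma$ and run $F$ otherwise. Set
$$\kappa=\gamma2^{-t},\qquad\eta=(1-e^{-\varepsilon})\kappa/2,\qquad f\big((x_1,r_1),\dots,(x_n,r_n)\big)=F'(x,r_1\oplus\dots\oplus r_n).$$

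**Algorithm 2: Randomizer of participant $i$.**

1. Draw a uniform string $r_i$.
2. Encode $(x_i,r_i)$ using the protocol of Theorem 4.3 that $(\eta/2,\beta/8)$-computes $f$.
3. Send the encoding using the protocol of Theorem 4.2 that $(\eta/2,\beta/8)$-computes the sum.

The analyzer adds all messages and decodes the sum. If $\mathcal M$ is order-invariant, then so is $f$, and the protocol is symmetric.

### 4.2 Proof of Theorem 4.1

**Privacy Guarantee.** Let $p_x$ be the distribution of $F'(x,r)$. Note that $\delta_0\le\eta/2$ and $(e^\varepsilon-1)\kappa=2e^\varepsilon\eta$. For neighbors $x,x'$ and every output $z$, the privacy of $\mathcal M$ gives
$$p_x(z)\le e^\varepsilon p_{x'}(z)-(e^\varepsilon-1)\kappa+(1+e^\varepsilon)\delta_0\le e^\varepsilon\big(p_{x'}(z)-\eta\big)\le e^{\varepsilon-\eta}p_{x'}(z).$$
The last step uses $p_{x'}(z)\le1$. Thus the value of $f$ is $(\varepsilon-\eta)$-DP. By Lemma 3.1, the sum of the encodings is $(\varepsilon-\eta/2)$-DP. By Lemma 3.1 again, the shuffled messages are $\varepsilon$-DP.

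**Utility Guarantee.** The two blocks fail with total probability at most $\beta/4$. The distance from $\mathcal M(x)$ is therefore at most $\delta_0+\gamma+\beta/4\le\beta$.

**Running Time.** We have $\log(1/\eta)=O(t+\log\frac1\beta+\log(2+\frac1\varepsilon))$. The branching programs of $f$ have size polynomial in the stated parameters. The bound follows from Theorems 4.2 and 4.3. ∎

### 4.3 Applications and Open Questions

**Corollary 4.4.** *For $\varepsilon\in[1/n,1]$, there are symmetric $\varepsilon$-DP shuffle protocols for the following tasks.*

1. *Selection. Given inputs in $\{0,1\}^k$, find a coordinate whose sum is within $O(\log k/\varepsilon)$ of the largest in expectation, in deterministic time $\mathrm{poly}(n,k)$.*
2. *Sparse histograms. Given inputs in $[d]$, release a histogram with $O(n)$ nonzero entries and expected $\ell_\infty$ error $O(\log d/\varepsilon)$, in deterministic time $\mathrm{poly}(n,\log d)$.*

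*Proof.* Apply Theorem 4.1 with $\beta=1/n$. Errors are at most $n$, so this adds at most 1 to the expected error.

For selection, use the exponential mechanism [MT07]. To approximate it within $\delta_0$, count each coordinate, look up its weight to polynomially many bits, and compare a random fraction of the total weight with the prefix sums.

For histograms, use the circuit of [KLW25, Appendix D], listing its output in order of item. It has constantly many stages, which sort, count equal keys, remove duplicates, or add noise drawn from tables. Its uniform integers can be approximated by scaling and rounding long random binary fractions.

Both computations take logarithmic space given polynomial-size tables. ∎

**Open Questions.** We do not know whether Theorem 4.1 can be made efficient for all polynomial-size circuits. An analogue of Fact 3.2 for circuits would suffice. Corollary 4.4 also does not give polylogarithmic communication per participant for histograms, which is asked for in [GKM23].

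## A Pointwise Secure Summation

### A.1 The Randomizer

For a character $\chi$ of $G$ and $g\in G$, define a set $B_{\chi,g}$ as follows. If $\chi$ is trivial, let $B_{\chi,g}=G$. If $\chi$ has order $r\ge2$, let
$$B_{\chi,g}=\{v:\ \chi(v-g)=e^{2\pi ij/r}\text{ for some integer }0\le j<\lfloor r/2\rfloor\}.$$
In the latter case the set contains between a third and a half of $G$.

All densities in this appendix are relative to the uniform distribution. For each of these sets $B$, define the density
$$w_B=\tfrac12+\tfrac{q}{2|B|}\mathbf 1_B.$$
It takes values in $[1/2,2]$. For nontrivial $\chi$ it is at least $3/2$ on $B$. Let $\gamma$ be the largest power of two that is at most $\beta/n$.

**Algorithm 3: Summation randomizer on input $x\in G$.**

1. With probability $1-\gamma$, send $m$ uniform elements conditioned on having sum $x$.
2. Otherwise, draw $(\chi,g)$ uniformly and send $m$ independent samples with density $w_{B_{\chi,g}}$.

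The analyzer adds all messages. It is correct with probability at least $1-n\gamma\ge1-\beta$.

### A.2 Proof of Theorem 4.2

Call $v\in G^{2m}$ *clustered* if, for some nontrivial $\chi$ and some $g$, at most $m/20$ of its entries lie outside $B_{\chi,g}$. Below, $I$ is a uniform $m$-element subset of $[2m]$, and $\bar I$ is its complement.

**Lemma A.1.** *Suppose that $v$ is not clustered, $\chi$ is nontrivial, and $w_1,\dots,w_{2m}\in[1/2,2]$. Then*
$$\Big|\mathbb E_I\prod_{j\in I}\chi(v_j)\prod_{j\in\bar I}w_j\Big|\le(2m+1)e^{-m/440}\ \mathbb E_I\prod_{j\in\bar I}w_j.$$

*Proof.* Write $\prod_j(z+w_j)=\sum_kc_kz^k$. After multiplication by $\binom{2m}m$, the expectation on the right is $c_m$. The expectation on the left becomes the coefficient of $z^m$ in $\prod_j(z\chi(v_j)+w_j)$.

Let $\rho=\sqrt{c_{m-1}/c_{m+1}}$. Here $c_{m-1}$ and $c_{m+1}$ are the elementary symmetric polynomials in $w$ of degrees $m+1$ and $m-1$. Each $(m+1)$-subset of $[2m]$ contains $\binom{m+1}2$ subsets of size $m-1$, and each $(m-1)$-subset lies in equally many $(m+1)$-subsets. Double counting gives $\rho\in[1/2,2]$.

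By Newton's inequalities, the positive sequence $c_k\rho^k$ is log-concave. It has equal values at $m-1$ and $m+1$, so its maximum is at $m$. Hence
$$\prod_j(\rho+w_j)\le(2m+1)c_m\rho^m.\tag{1}$$

Fix $z$ with $|z|=\rho$, and let $r$ be the order of $\chi$. A closed quarter circle contains at most $\lfloor r/4\rfloor+1\le\lfloor r/2\rfloor$ of the $r$-th roots of unity, and they are consecutive. So the elements $u$ with $|\arg(z\chi(u))|\le\pi/4$ all lie in one set $B_{\chi,g}$. Since $v$ is not clustered, more than $m/20$ indices $j$ have $|\arg(z\chi(v_j))|>\pi/4$. For each of them,
$$\frac{|z\chi(v_j)+w_j|^2}{(\rho+w_j)^2}\le1-\frac{2\rho w_j}{(\rho+w_j)^2}\Big(1-\cos\frac\pi4\Big)\le1-\frac8{25}\Big(1-\cos\frac\pi4\Big)\le e^{-1/11}.$$
For all other indices the ratio is at most 1. Therefore
$$\Big|\prod_j(z\chi(v_j)+w_j)\Big|\le e^{-m/440}\prod_j(\rho+w_j).$$
Cauchy's coefficient estimate and (1) finish the proof. ∎

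**Privacy Guarantee.** The two lines of Algorithm 3 have densities
$$h_x(u)=q\,\mathbf 1\Big[\sum_j u_j=x\Big]=\sum_\chi\overline{\chi(x)}\prod_j\chi(u_j),\qquad J(u)=\mathbb E_{\chi,g}\prod_jw_{B_{\chi,g}}(u_j).$$
The shuffled messages of two participants with inputs $x,y$ therefore have density
$$\begin{aligned}p_{x,y}(v)={}&(1-\gamma)^2\,q\,\mathbf 1\Big[\sum_jv_j=x+y\Big]\,\mathbb E_Ih_x(v_I)\\&+\gamma(1-\gamma)\,\mathbb E_I\big[(h_x(v_I)+h_y(v_I))J(v_{\bar I})\big]+\gamma^2\,\mathbb E_I\big[J(v_I)J(v_{\bar I})\big].\end{aligned}\tag{2}$$
Choose $m=O(\log\frac{qn}{\eta\beta})$ so that both $q(2m+1)e^{-m/440}$ and $q^6\gamma^{-2}e^{-m/16}$ are at most $\theta:=\eta/(3n)$.

*Case 1: $v$ is not clustered.* Expand $h_x$ in characters and apply Lemma A.1 to the nontrivial ones. For all weights in $[1/2,2]$,
$$\mathbb E_I\Big[h_x(v_I)\prod_{j\in\bar I}w_j\Big]\in[1-\theta,1+\theta]\cdot\mathbb E_I\prod_{j\in\bar I}w_j.$$
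Use this with $w_j=1$ in the first term of (2), and with $w_j=w_B(v_j)$ for each $B$ in the second. Thus $p_{x,y}(v)$ is within a factor $1\pm\theta$ of a quantity that depends only on $v$ and $x+y$.

*Case 2: $v$ is clustered in $B$.* We have $J(u)\ge q^{-2}\prod_jw_B(u_j)$. So the last term of (2) is at least
$$\gamma^2q^{-4}(3/2)^{2m}\,3^{-m/20}.$$
Since $h_x\le q$ and $J\le2^m$, the other terms total at most $q^22^m$. Their ratio to the last term is at most
$$q^6\gamma^{-2}(8/9)^m3^{m/20}\le q^6\gamma^{-2}e^{-m/16}\le\theta.$$
The last term does not depend on the inputs.

Since $(1+\theta)/(1-\theta)\le e^{3\theta}$, both cases give $p_{x,y}\approx_{\eta/n}p_{x',y'}$ whenever $x+y=x'+y'$.

Adding the messages of other participants and reshuffling is post-processing. Any two datasets with the same sum are connected by at most $n-1$ changes, each of which preserves the sum of two inputs. This proves $\eta$-security. The same argument applies to every subset of participants.

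**Running Time.** For $G=\mathbb F_2^s$ or $\mathbb Z_{2^s}$, a nontrivial $\chi$ has even order. Adding any $g_0$ with $\chi(g_0)=-1$ exchanges $B_{\chi,g}$ and its complement. To sample from $w_B$, draw a uniform $v$ and, if $v\notin B$, add $g_0$ with probability $1/2$. Finding $g_0$ and testing membership in $B$ take $\mathrm{poly}(s)$ time. ∎

### A.3 Private Summation and a Lower Bound

By Lemma 3.1, Theorem 4.2 converts any $\varepsilon$-DP aggregation protocol into an $(\varepsilon+\eta)$-DP shuffle protocol. The same holds for every subset of participants whose sum is $\varepsilon$-DP.

**Corollary A.2.** *For $\varepsilon\in[1/n,1]$, there is a symmetric $\varepsilon$-DP shuffle protocol for summing numbers in $[0,1]$ with root mean squared error $(\sqrt2+O(1/n))/\varepsilon$. Each participant always sends $O(\log n)$ messages of $O(\log n)$ bits.*

*Proof.* We follow the reduction of [BBGN20]. Let $\varepsilon'=\varepsilon(1-1/n)$. Let $Z$ be an integer random variable with $\Pr[Z=z]\propto e^{-\varepsilon'|z|/n^2}$, so that $\mathrm{Var}\,Z\le2n^4/\varepsilon'^2$. It is a sum of $n$ i.i.d. variables $Z_i$, each a difference of negative binomials.

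Let $q$ be the least power of two that is at least $n^7$. Participant $i$ sends $\lfloor n^2x_i\rfloor+Z_i\bmod q$ using Theorem 4.2 with $\eta=\varepsilon/n$ and $\beta=n^{-4}$. The sum is $\varepsilon'$-DP, so the view is $\varepsilon$-DP.

The analyzer lifts the sum to $[-q/2,q/2)$, divides by $n^2$, and clamps to $[0,n]$. Wraparound requires $|Z|\ge q/4$, which has probability $O(n^{-8})$ by Chebyshev's inequality. Failures and wraparound therefore contribute $O(n^{-2})$ to the mean squared error. Rounding contributes at most $1/n$ to the error, and the noise has standard deviation at most $\sqrt2/\varepsilon'$. ∎

The next bound uses the generating function method of [GGKMPV20].

**Proposition A.3.** *Suppose that a symmetric shuffle protocol $(\eta,1/4)$-computes the sum over $\mathbb Z_2$, with $m$ messages from an alphabet of size $k\ge2$. Then $m\log k=\Omega(\log(n/\eta))$.*

*Proof.* Let $Y_1,\dots,Y_m$ be the messages on input $x$, in random order, and let $\phi_x(z)=\mathbb E\prod_jz_{Y_j}$. Compare the all-zero dataset with one containing $n'$ ones, where $n'\in\{n-1,n\}$ is even. Security gives $(\phi_1(z)/\phi_0(z))^{n'}\in[e^{-\eta},e^\eta]$ for positive $z$. Hence $|\phi_1-\phi_0|\le\eta/(n-1)$ on $[0,1]^k$.

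By polarization, the probabilities of a tuple $(y_1,\dots,y_m)$ under the two inputs differ by
$$\frac1{m!}\sum_{T\subseteq[m]}(-1)^{m-|T|}(\phi_1-\phi_0)\Big(\sum_{j\in T}e_{y_j}\Big),$$
where $e_y$ is a standard basis vector. By homogeneity, this is at most $(2e)^m\eta/(n-1)$ in absolute value. Correctness forces the two message distributions to have $\ell_1$ distance at least 1. Thus $(2ek)^m\ge(n-1)/\eta$. ∎

## B Pointwise Secure Computation of General Functions

### B.1 Oblivious Transfer

**Lemma B.1.** *Suppose that a sender holds $(c_0,c_1)\in\mathbb F_2^2$ and a receiver holds $y\in\mathbb F_2$. There is an aggregation protocol over an $\mathbb F_2$-vector space that $(\eta,\beta)$-computes $c_y$ in deterministic time $\mathrm{poly}(\log\frac1{\eta\beta})$.*

*Proof.* We build the protocol in four steps. Its parameters are a power of two $\rho\le1/128$, the integer $N=\rho^{-3}$, and an integer $k$.

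**Step 1: A weak transfer.** In one *trial*, over $\mathbb F_2^3$, each party is independently active with probability $\rho$. Each occurrence of $*$ below is a fresh uniform bit.

- An active sender draws a uniform bit $\sigma$ and outputs $(0,\sigma,c_\sigma)$.
- An active receiver draws a uniform bit $\tau$. It outputs $(0,\tau,0)$ if $\tau=y$, and $(0,\tau,*)$ otherwise.
- An inactive sender outputs $(1,0,*)$.
- An inactive receiver outputs $(1,1,*)$.

Put $u=c_y$ and $v=c_{1+y}$. The sum has the following distribution $Q_{u,v}$, which depends on the inputs only through $u$ and $v$.

| Sum | Probability |
|---|---|
| $(0,0,u)$ | $3\rho^2/8$ |
| $(0,0,1+u)$ | $\rho^2/8$ |
| $(0,1,v)$ | $(1-\rho)^2/2+3\rho^2/8$ |
| $(0,1,1+v)$ | $(1-\rho)^2/2+\rho^2/8$ |
| each $(1,\cdot,\cdot)$ | $\rho(1-\rho)/2$ |

A *block* consists of $N$ independent trials. The analyzer estimates $u$ by majority among the sums of the form $(0,0,\cdot)$. If $W$ is the number of wrong votes minus the number of right votes, the error probability is at most
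$$\mathbb E\,2^W=(1-\rho^2/16)^N\le e^{-1/(16\rho)}.$$

On the other hand, $\chi^2(Q_{u,0}\|Q_{u,1})\le\rho^4/(4(1-\rho)^2)\le\rho^4$. Relative entropy is at most $\chi^2$ and is additive, so Pinsker's inequality gives
$$\mathrm{TV}(Q_{u,0}^{\otimes N},Q_{u,1}^{\otimes N})\le\sqrt{N\rho^4/2}\le1/16.$$

Write $Q_{u,v}^{\otimes N}=\bar Q_u+(-1)^vD_u$. Then $\Delta=|D_0|+|D_1|$ has total mass at most $1/8$. We claim that some distribution $\nu_0\ge2\Delta$ can be sampled in deterministic time $\mathrm{poly}(N)$.

The function $\Delta$ is constant on each *type*, meaning the set of sequences with given counts of the eight possible sums. There are at most $(N+1)^8$ types, and their masses are explicit dyadic rationals. Choose each type with probability four times its $\Delta$-mass, and put the remaining probability on any one type. Then permute a representative sequence, using a distribution that gives every permutation probability at least $1/(2\cdot N!)$. Reducing a long enough random integer modulo $N!$ provides such a distribution. This proves the claim.

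**Step 2: Reducing the leak.** The sender splits $c_0$ and $c_1$ independently into $k$ uniform additive shares. The parties run one block for each pair of shares, with the receiver using $y$ throughout. The analyzer adds the $k$ decoded bits. Call this a *transfer*.

Its view has distribution $\Gamma_{u,v}=\mathbb E\bigotimes_iQ_{u_i,v_i}^{\otimes N}$, where $(u_i)$ and $(v_i)$ are independent sharings of $u$ and $v$. Expand the product and average over $(v_i)$. Only two terms survive:
$$\Gamma_{u,v}=\mathbb E_{(u_i)}\Big[\bigotimes_i\bar Q_{u_i}+(-1)^v\bigotimes_iD_{u_i}\Big].$$
Hence $|\Gamma_{u,1}-\Gamma_{u,0}|\le2^{1-k}\nu_0^{\otimes k}$. The samplable distribution $\nu_1=\frac12\nu_0^{\otimes k}+\frac18\sum_{u,v}\Gamma_{u,v}$ therefore satisfies
$$\Gamma_{u,v}\le8\nu_1,\qquad|\Gamma_{u,v}-\Gamma_{u,0}|\le8\cdot2^{-k}\nu_1.\tag{3}$$

**Step 3: Making the protocol split.** Let $\xi=(c_0,c_1,1)$ be a row vector and $\zeta=(1+y,y,0)^{\mathsf T}$ a column vector. Both are nonzero, and $\xi\zeta=c_y$. The sender draws a uniform $X\in\mathrm{GL}_3(\mathbb F_2)$, and the receiver draws a uniform $Y\in\mathrm{GL}_3(\mathbb F_2)$.

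In $H=\mathbb F_2^3\times\mathbb F_2^3$, they output $(\xi X^{-1},0)$ and $(0,Y^{-1}\zeta)$ respectively.

In $A$, they run 27 independent transfers indexed by $i,j,l\in[3]$. The sender draws uniform bits $r_{ijl}$ subject to $\sum_lr_{ijl}=0$ for all $i,j$. Its input to transfer $(i,j,l)$ is $(r_{ijl},\,r_{ijl}+X_{il})$, and the receiver's input is $Y_{lj}$. The selected bit is
$$o_{ijl}=r_{ijl}+X_{il}Y_{lj}.$$
The analyzer recovers $XY$ from these bits and outputs $(\xi X^{-1})(XY)(Y^{-1}\zeta)=c_y$. Neither $A$-component depends on the real inputs, so the protocol is split.

We claim that the joint distribution of $(o,\xi X^{-1},Y^{-1}\zeta)$ depends only on $c_y$. Given $X$ and $Y$, the bits $o$ are a uniform sharing of $XY$. It therefore suffices to consider the triple $(XY,\xi X^{-1},Y^{-1}\zeta)$.

Choose a basis whose first vector is $\zeta$, and in which $\xi$ is $(1,0,0)$ if $\xi\zeta=1$ and $(0,1,0)$ otherwise. This shows that any other nonzero pair with the same product has the form $(\xi g,g^{-1}\zeta)$ for an invertible $g$. The bijection $(X,Y)\mapsto(Xg,g^{-1}Y)$ then gives that pair the same triple, which proves the claim.

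Let $P_x$ be the distribution of the view on input $x=((c_0,c_1),y)$. Let $\hat P_x$ be obtained by replacing each transfer's distribution $\Gamma_{o_{ijl},v}$ with $\Gamma_{o_{ijl},0}$. By the claim, $\hat P_x$ depends only on $c_y$. Condition on $X,Y,r$, replace the 27 factors one at a time, and use (3). With $\nu=\nu_1^{\otimes27}$ and $C=27\cdot8^{27}$, this gives
$$|P_x(a,h)-\hat P_x(a,h)|\le C2^{-k}\nu(a).$$
Thus $P_x(a,h)\le P_{x'}(a,h)+2C2^{-k}\nu(a)$ whenever $x$ and $x'$ have the same selected bit.

**Step 4: Purification.** Take a power of two $\gamma\in(\beta/8,\beta/4]$. Choose $k=O(\log\frac1{\eta\beta})$ so that
$$2C2^{-k}\le(\eta/2)(\gamma/2)^2/64.$$
Then choose $1/\rho=O(\log(k/\beta))$ so that $27ke^{-1/(16\rho)}\le\beta/2$. Proposition 3.3, with two participants and $|H|=64$, gives security $\eta/2$ and failure probability at most $\beta$.

Finally, a bounded number of fair coins cannot sample $X$ and $Y$ exactly uniformly. With $O(\log(1/\eta))$ coins, we can sample each within a factor $e^{\pm\eta/8}$ of uniform at every point. This changes the probability of any view by a factor within $e^{\pm\eta/4}$, so the final security is $\eta$. The failure bound holds for all $X,Y$ and is unaffected. ∎

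### B.2 Proof of Theorem 4.3 without Symmetry

We use the reduction of [HIKR23]. Let $w\in\{0,1\}^{nb}$ be the concatenated input. Participant 1 samples the labels of Fact 3.2, and writes the labels selected by its own input bits into dedicated coordinates.

For every other input bit $w_j$ and every label position $p$, we run Lemma B.1 in separate coordinates. Participant 1 is the sender, with input $(L_{j,0}[p],L_{j,1}[p])$. The owner of $w_j$ is the receiver, and everyone else contributes zero. If there are $T$ copies, each uses parameters $(\eta/T,\beta/T)$.

The analyzer recovers $L_w$, and hence $f(w)$, with probability at least $1-\beta$. Any two choices of inputs and labels with the same $L_w$ give views related by $\approx_\eta$. The distribution of $L_w$ depends only on $f(w)$, so Lemma 3.1 with $\varepsilon=0$ proves security. All running times are polynomial. ∎

## C Removing Participant Identities

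We now complete the proof of Theorem 4.3. Let $f$ be order-invariant, and let $L=\lceil\log_2(4/\beta)\rceil$. Take the protocol $\Pi=(R_1,\dots,R_n)$ over $G=\mathbb F_2^s$ from Appendix B.2 that $(\eta/L,\beta/4)$-computes $f$.

The participants will choose random slots, and the one with the $j$-th smallest slot will play role $j$. A participant does not know its rank, so it prepares every role. Masks ensure that only the correct combination can be read.

### C.1 Construction

Let $K$ be the least power of two that is at least $n^2$. Consider the directed graph with vertices $(\sigma,j)$, for $0\le\sigma\le K$ and $0\le j\le n$. Layer $\sigma\in[K]$ has two kinds of edges:

- *stay edges* $(\sigma-1,j)\to(\sigma,j)$, for $0\le j\le n$;
- *move edges* $(\sigma-1,j-1)\to(\sigma,j)$, for $1\le j\le n$.

The source is $(0,0)$ and the sink is $(K,n)$.

Let $\mathbb F=\mathbb F_{2^\lambda}$, where $\lambda\ge s$ is chosen below. Let $\pi:\mathbb F\to G$ be a surjective $\mathbb F_2$-linear map. The protocol makes $L$ parallel *attempts*, each with the following coordinates:

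- a *name cell* in $\mathbb F_2\times\mathbb F$ for each layer;
- a *key cell* in $\mathbb F^{n-1}$ for each move edge;
- a *main cell* in $G$ for each edge.

All name and key cells form $A$, and all main cells form $H$. Note that $|H|$ does not depend on $\lambda$.

**Algorithm 4: Symmetric randomizer on input $x$.** Draw a uniform name $u\in\mathbb F$. In each attempt, start from zero and do the following with fresh randomness.

1. Draw a uniform slot $\sigma\in[K]$, and add $(1,u)$ to its name cell.
2. Draw a uniform function $\phi$ from vertices to $G$ that vanishes at the source and the sink. Add $\phi(\text{head})-\phi(\text{tail})$ to the main cell of each edge.
3. In layer $\sigma$, add an independent uniform element to the main cell of each stay edge. For each $j\in[n]$, add a sample of $R_j(x)$ to the main cell of the move edge entering $(\sigma,j)$.
4. For each move edge outside layer $\sigma$, draw a uniform $r\in\mathbb F$. Add $r(1,u,\dots,u^{n-2})$ to its key cell and $\pi(ru^{n-1})$ to its main cell.

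This protocol is split, since the input affects only main cells.

### C.2 Analysis

**Privacy Guarantee.** Fix all names and slots, and suppose that the names are distinct. The attempts are then independent, so consider one of them. Call an edge *open* if it is a move edge in an occupied layer or a stay edge in an empty layer. Call all other edges *closed*.

A closed stay edge has a uniform independent main cell, by line 3. For a closed move edge, all $n$ participants execute line 4. The Vandermonde matrix of their names is invertible, so the key cell and $\sum_ir_iu_i^{n-1}$ are jointly uniform. Its main cell is therefore also uniform and independent of the rest of the view.

For an open move edge, at most $n-1$ participants execute line 4. Their vectors $(1,u_i,\dots,u_i^{n-2})$ are linearly independent. Hence the key cell determines their values $r_i$, and so determines the mask added in line 4.

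Subtract these masks. Each open edge now holds $\Phi(\text{head})-\Phi(\text{tail})$, plus the encodings from line 3 if it is a move edge. Here $\Phi=\sum_i\phi_i$ is uniform and independent at all vertices except the source and the sink, where it is zero. These unmasked values are independent of the key cells.

Every vertex has at most one incoming and one outgoing open edge, so the open edges form vertex-disjoint paths. A path that does not contain both the source and the sink has at most one fixed value of $\Phi$. Its cells are therefore independent and uniform.

The path from the source ends at $(K,j)$, where $j$ is the number of occupied slots. There are two cases.

*Case 1: Two participants share a slot.* No path joins the source to the sink, so the attempt's view is independent of the inputs.

*Case 2: All slots are distinct.* Let $\tau(j)$ be the participant with the $j$-th smallest slot. The cells on the path from source to sink are uniform subject to having sum
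$$R_1(x_{\tau(1)})+\dots+R_n(x_{\tau(n)}).\tag{4}$$
This is a view of $\Pi$ on a permutation of $x$.

Thus, given distinct names and the slots, the whole view is an input-independent post-processing of at most $L$ independent views of $\Pi$ on permutations of $x$. Since $f$ is order-invariant, the conditional views satisfy $\approx_\eta$ whenever $f(x)=f(x')$.

It remains to handle equal names. Let $\nu$ be the distribution of the $A$-component of the sum, conditioned on participants 1 and 2 having the same name. It does not depend on the inputs, and it can be sampled by simulating the participants. By symmetry and a union bound over pairs, the unconditional views satisfy
$$P_x(a,h)\le e^\eta P_{x'}(a,h)+n^22^{-\lambda}\nu(a)\qquad\text{whenever }f(x)=f(x').$$
Let $\gamma$ be the largest power of two that is at most $\beta/(4n)$. Choose the least $\lambda\ge s$ with
$$n^22^{-\lambda}\le\eta(\gamma/2)^n/|H|.$$
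Proposition 3.3 now gives a symmetric protocol with security $\eta$.

**Utility Guarantee.** An attempt has distinct slots exactly when $n$ of its name cells have first coordinate 1. The analyzer takes the first such attempt and reads the names. It removes the masks along the open path from the source, computes (4), and applies the analyzer of $\Pi$.

Each attempt has distinct slots with probability at least $1/2$. The total failure probability is therefore at most
$$2^{-L}+n^22^{-\lambda}+\beta/4+n\gamma\le\beta.$$

**Running Time.** We have $\log_2|H|=LK(2n+1)s$, so
$$\lambda=O\big(Ln^3s+n\log(n/\beta)+\log(1/\eta)\big).$$
The field can be constructed in deterministic polynomial time [Sho90]. Every random choice uses a bounded number of fair coins, and decoding is linear algebra. This completes the proof of Theorem 4.3. ∎

## D Related Work

**Additive Randomized Encodings.** Halevi et al. [HIKR23] introduced secure computation from a single sum. They characterized the two-party Boolean functions with perfectly secure encodings and gave general computationally secure encodings. Bitansky et al. [BEGI25] achieved statistical security for all functions, and theirs is the closest result to Theorem 4.1. The plan of amplifying a leaky encoding and then applying garbling comes from these two works. Our contributions are pointwise security, which pure DP requires, and a symmetric protocol that retains it.

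The additive sharing in Step 2 of Lemma B.1 is standard amplification of weak oblivious transfer [DKS99]. Step 3 uses Kilian's randomization of products [Kil88]. Appendix C combines Shamir's threshold sharing with the Benaloh–Rudich scheme for graph connectivity (see [Bei11]). Its threshold masks play a role similar to the capped sums of [HIKR23].

**Pure Shuffle Protocols.** A rare input-independent mode that covers the tails appears in [GGKMPV20, CY21, GKM23], where the tails are those of message counts. Algorithm 3 applies this idea to the additive shares of [IKOS06], with a mode tailored to the characters of the group. The reduction to two participants follows [IKOS06, CY21].

**Limits of the Shuffle Model.** Known lower bounds for selection assume robustness to dropouts [CU21] or few messages per participant [CGKM21, BHNS20]. Theorem 4.1 shows that some such assumption is necessary even when $\delta=0$. With two rounds and an honest majority, the shuffle model supports general secure computation [BHNS20]. Our protocols use one round.

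**Finite Computers.** Balcer and Vadhan [BV19] introduced the purification on which Proposition 3.3 is modeled. Kerschbaum, Lee and Wu [KLW25] use it to build deterministic-time noise samplers, and implement their sparse histogram by a circuit of near-linear size. Their route through multiparty computation is much more efficient for that task than Corollary 4.4. Ours needs only one anonymous transmission from each participant, and applies to every pure DP mechanism with finite domain and range.
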